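\documentclass[12pt]{amsart}
\usepackage{amssymb,euscript,hyperref}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\bC}{\mathbb C}
\newcommand{\bL}{\mathbb L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\scrB}{\EuScript B}
\newcommand{\scrC}{\EuScript C}
\newcommand{\scrD}{\EuScript D}
\newcommand{\scrH}{\EuScript H}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\ev}{\mathit{ev}}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\gr}{\mathit{gr}}

\title{Disjoint Lagrangian spheres in cubic hypersurfaces}
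\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of pairwise disjoint (or pairwise disjoinable) Lagrangian spheres in a smooth projective cubic hypersurface of any odd complex dimension $n \geq 3$. For $n = 3,5,7$ the bound is sharp, and equals the maximal number of nodes on a cubic: $10$, $35$ and $126$, respectively. The proof uses odd classes in Hochschild cohomology to carry the spheres to a homogeneous degeneration of the mirror.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
When a projective hypersurface with $r$ nodes is smoothed, the nodes turn into $r$ disjoint Lagrangian spheres. Hodge theory limits the number of nodes \cite{varchenko}, but says nothing about Lagrangian spheres of other origins. At the start of \cite{seidel}, Seidel asks how the two counting problems compare.

In even complex dimension, disjoint Lagrangian spheres are linearly independent in homology, so there is at least some bound. In odd dimension that argument is unavailable. To our knowledge, finiteness has not been established for any hypersurface of degree $\geq 3$ and odd dimension $\geq 3$. This paper treats degree three, where the algebro-geometric side is completely understood.

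\begin{example} \label{th:segre}
For odd $n$, consider the $n$-dimensional cubic $\{\sum z_i = \sum z_i^3 = 0\} \subset \bC P^{n+2}$. It has a node at each point whose coordinates are half $+1$ and half $-1$. There are
\begin{equation} \label{eq:nodes}
\binom{n+2}{(n+3)/2}
\end{equation}
such points, which is exactly Varchenko's upper bound. For $n = 3$ this is Segre's cubic, with ten nodes.
\end{example}

\subsection{Known restrictions}
Seidel \cite{seidel} proves finiteness for Liouville manifolds which carry a dilation in the sense of \cite{seidel-solomon}. He also shows that affine hypersurfaces of degree $\geq 3$ have no dilation in characteristic zero \cite[Example 2.7]{seidel}. Li \cite{li} studies the weaker notion of cyclic dilation, and applies it to the homological nontriviality of odd-dimensional Lagrangian spheres.

For closed manifolds, there are bounds when the quantum cohomology is semisimple \cite{entov-polterovich,biran-cornea}. That fails for an odd-dimensional cubic, because of its odd cohomology. Some hypothesis is certainly needed: Keating, Smith and Wemyss \cite[Proposition 6.11]{ksw} construct a closed symplectic six-manifold containing infinitely many disjoint Lagrangian spheres.

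\subsection{New results}
Throughout, $X \subset \bC P^{n+1}$ is a smooth cubic hypersurface of odd dimension $n \geq 3$, with the Fubini--Study form.

\begin{theorem} \label{th:main}
Let $L_1,\dots,L_r \subset X$ be Lagrangian spheres, any two of which are disjoint or can be made so by a Hamiltonian isotopy. Then
\begin{equation} \label{eq:bound}
r \leq \sum_{s \in \bZ} \binom{n+2}{(n+3)/2 + 6s}.
\end{equation}
\end{theorem}

The term $s = 0$ is \eqref{eq:nodes}, and for $n \leq 7$ there are no others. In those dimensions, Seidel's question therefore has a complete answer.

\begin{corollary} \label{th:sharp}
The maximal number of pairwise disjoint Lagrangian spheres is $10$ for the cubic threefold, $35$ for the cubic fivefold, and $126$ for the cubic sevenfold. The same holds for their affine parts (complements of smooth hyperplane sections).
\end{corollary}

For $n = 9$ the maximum is $462$ or $463$. In general, the ratio between \eqref{eq:bound} and \eqref{eq:nodes} is $O(\sqrt{n})$, and we do not know the exact maximum for $n \geq 9$.

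In dimension three, a Lagrangian sphere could a priori have zero Floer cohomology, and so be invisible to the Fukaya category. We exclude this separately.

\begin{theorem} \label{th:essential}
Every Lagrangian sphere in a smooth cubic threefold has nonzero rational homology class.
\end{theorem}

Here is the idea behind Theorem \ref{th:main}. Set $m = n+2$ and
\begin{equation} \label{eq:w}
W_b = u_1^3 + \cdots + u_m^3 - b\, u_1 \cdots u_m.
\end{equation}
By Sheridan's mirror theorem \cite{sheridan}, Lagrangian spheres in $X$ give equivariant matrix factorizations of $W_1$. The potential $W_0$ is homogeneous, and its scaling symmetry can do the work of a dilation. The difficulty is that morphism spaces normally jump as $b \rightarrow 0$.

For cubics, the class of the deformation \eqref{eq:w} is a product $\xi\eta$ of two odd classes in Hochschild cohomology. Odd classes behave like derivations, and the whole deformation turns out to be a Moyal twist by $\xi$ and $\eta$. The classes of disjoint spheres span an isotropic subspace, so $\xi$ can be chosen to preserve all the spheres at once. They then survive the twist, with unchanged morphism spaces, all the way to $b = 0$.

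This specialization result (Theorem \ref{th:specialize}) is the main new point. Deforming an algebra by two commuting derivations is an idea of Gerstenhaber \cite{gerstenhaber}. The principle that rigid objects are equivariant is taken from \cite{seidel-am} and \cite{kmv}. The final count is a signature estimate, of the kind that underlies topological proofs of the semicontinuity of the spectrum \cite{bnr}.

\subsection{Contents}
Section \ref{sec:background} collects the results from the literature that we use. Section \ref{sec:main} states two algebraic results and derives Theorem \ref{th:main} from them. They are proved in Section \ref{sec:chain}. Section \ref{sec:three} proves Theorem \ref{th:essential}, and is independent of the rest. Section \ref{sec:analogy} is informal.

\section{Background} \label{sec:background}

\subsection{Gradings}
All algebra is over $\bC$. Note that $m = n+2$ is odd and at least $5$.

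\begin{setup}
Let $\bL$ be the abelian group with generators $\vartheta_1,\dots,\vartheta_m$ and relations $3\vartheta_1 = \cdots = 3\vartheta_m$. Denote that common element by $c$. For $\ell = \sum k_i\vartheta_i$, write $|\ell| = \sum k_i \in \bZ$ and $w_i(\ell) = k_i \in \bZ/3$. Set
\[
\sigma = \vartheta_1 + \cdots + \vartheta_m, \qquad \beta = \sigma - nc.
\]
Then
\begin{equation} \label{eq:degrees}
2\sigma + \beta = 2c, \quad |c| = 3, \quad |\sigma| = m, \quad |\beta| = 6-2m, \quad w_i(\sigma) = w_i(\beta) = 1.
\end{equation}
In the finite group $\bar\bL = \bL/\bZ\beta$, the element $c$ has order $2n-2$. The quotient $\bar\bL/\bZ c$ is the character group of
\[
\Gamma = \{ g \in (\bC^*)^m \,:\, g_i^3 = 1, \; g_1 \cdots g_m = 1\}.
\]
\end{setup}

The element $c$ plays the role of cohomological degree one. Thus, an $A_\infty$-operation $\mu^k$ has degree $(2-k)c$, and the $k$-linear component of a Hochschild cochain of degree $\ell$ has degree $\ell - kc$. We call the component with $k = 0$ the {\em constant term}. Koszul signs are governed by $|\ell|$ mod $2$. Algebras and modules are taken to be strictly unital, and cochains normalized. We write $E(\ell)$ for a shift of the grading, so that $E[1] = E(c)$.

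\subsection{The mirror family}
Give $u_i$ degree $2\vartheta_i$, and $b$ degree $\beta$. Then $W_b$ has degree $2c$. Let $A$ be the minimal model, over $\bC[b]$, of the endomorphism algebra of the Koszul matrix factorization of $W_b$ at the origin. It is an $\bL$-graded $A_\infty$-algebra, whose underlying associative algebra is
\[
\Lambda[\theta_1,\dots,\theta_m] \otimes \bC[b], \qquad \deg \theta_i = \vartheta_i.
\]
Setting $b = 0$ gives an $\bL$-graded algebra $A_0$, and setting $b = 1$ gives an $\bar\bL$-graded algebra $A_1$.

For $b = 0,1$, let $\scrD_b$ be the derived category of perfect $\bar\bL$-graded $A_b$-modules. In it we write
\[
\Hom^*(E,F) = \bigoplus_{k \in \bZ/(2n-2)} \Hom(E,F[k]).
\]
Let $\scrD^{\gr}$ be the derived category of perfect $\bL$-graded $A_0$-modules. These are split-closed categories of (equivariant or graded) matrix factorizations of the isolated singularity $W_b$ at the origin \cite{dyckerhoff,pv}. We need three standard facts about them.

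\begin{itemize}
\item $A_b$ is homologically smooth \cite{dyckerhoff}. Hence, any module with finite-dimensional cohomology is perfect.
\item Serre duality takes the form $\Hom(E,F) \cong \Hom(F,E(\sigma))^\vee$; see \cite{murfet,pv}.
\item $\scrD^{\gr}$ has a full exceptional collection which consists of shifts of the free module $A_0$ \cite{futaki-ueda}. Hence, those shifts span its Grothendieck group.
\end{itemize}

The group $\Gamma$ acts on $A$ through the grading. We grade $A \rtimes \Gamma$ by $\bL$, placing $\Gamma$ in degree $0$. This algebra has an additional grading by $\Gamma$, whose pieces we call {\em sectors}.

Using the idempotents of $\bC[\Gamma]$, the category of perfect $\bar\bL$-graded $A_b \rtimes \Gamma$-modules splits into orthogonal blocks, each equivalent to $\scrD_b$. Shifts permute the blocks transitively, with stabilizer $\bZ c$. We identify $\scrD_b$ with one block. Then $\Hom^*(E,F)$ is the total $\bZ/2$-graded morphism space over $A_b \rtimes \Gamma$.

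\subsection{Lagrangian spheres}
The minimal Chern number of $X$ is $n-1 \geq 2$. A Lagrangian sphere therefore bounds no discs of Maslov index $2$. It is an object of the summand $\EuScript F(X)_0$ of the monotone Fukaya category, and admits a $\bZ/(2n-2)$-grading.

\begin{theorem}[Sheridan {\cite[Section 1.4]{sheridan}}] \label{th:hms}
There are Lagrangian spheres $S_\chi \subset X$, indexed by the characters of $\Gamma$, which split-generate $\EuScript F(X)_0$. The $\bZ/2$-graded endomorphism $A_\infty$-algebra of $\bigoplus_\chi S_\chi$ is quasi-isomorphic to $A_1 \rtimes \Gamma$, with the summands corresponding to the idempotents of $\bC[\Gamma]$.
\end{theorem}

\begin{corollary} \label{th:graded-hms}
Each graded Lagrangian sphere $L \subset X$ determines an object $E_L$ of $\scrD_1$, in such a way that $\Hom^*(E_L,E_{L'}) \cong \HF^*(L,L')$ as $\bZ/(2n-2)$-graded spaces.
\end{corollary}

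\begin{proof}
Take $E_L$ to be the Yoneda module of $L$. We only need to see that Theorem \ref{th:hms} is compatible with gradings. These are built into Sheridan's proof, but can also be recovered from the statement, as follows.

For $\chi \neq \chi'$, the space $\HF^*(S_\chi,S_{\chi'})$ has dimension at most one. Hence each $\theta_i$, considered as a morphism between two of the spheres, is homogeneous. Let $\vartheta_i$ act on the set of graded spheres $S_\chi$ by moving along $\theta_i$, with the target graded so that $\theta_i$ has degree $0$. These operations commute, since $\theta_i\theta_j = -\theta_j\theta_i \neq 0$ for $i \neq j$. The term $u_i^3$ makes the Massey product $\langle \theta_i,\theta_i,\theta_i \rangle$ a unit, so $3\vartheta_i$ acts as $[1]$. The product $\theta_1\cdots\theta_m$ generates $\HF^n(S_\chi,S_\chi)$, so $\sigma$ acts as $[n]$. We get a simply transitive action of $\bar\bL$, which says that the two gradings agree on cohomology.

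The $A_\infty$-isomorphisms between minimal models which induce the given map on cohomology form a torsor for a pro-unipotent group. The gradings make a finite cyclic group act on this torsor. In characteristic zero such an action has a fixed point, which is a graded isomorphism.
\end{proof}

\subsection{Hochschild invariants}
Let $\Gamma^\circ \subset \Gamma$ consist of those $g$ with $g_i \neq 1$ for all $i$. It has $(2^m-2)/3$ elements.

\begin{proposition} \label{th:hh}
(i) $\HH^*(A_0 \rtimes \Gamma)$ has a basis consisting of $1$, classes $\xi_g$ of degree $\sigma$ for $g \in \Gamma^\circ$, and a class $\kappa$ of degree $2\sigma$. The class $\xi_g$ lies in the sector $g$. The product $\xi_g\xi_h$ is a nonzero multiple of $\kappa$ if $gh = 1$, and zero otherwise.

(ii) $\HH_{\mathit{even}}(A_1 \rtimes \Gamma)$ has dimension $\#\Gamma^\circ$. It carries a nondegenerate bilinear form, whose value on the Chern characters of $E$ and $F$ is the Euler characteristic of $\Hom^*(E,F)$. There is a linear functional $\mathit{tr}$ on $\HH_{\mathit{odd}}(A_1 \rtimes \Gamma)$ which induces the Serre duality pairings.
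\end{proposition}

\begin{proof}
Both groups are sums, over $g \in \Gamma$, of $\Gamma$-invariant parts of the Jacobian rings of $W_b|\mathrm{Fix}(g)$. For cohomology, one twists by the determinant of the normal space to $\mathrm{Fix}(g)$, each normal direction having degree $\vartheta_i$ \cite{shklyarov}. For homology, one twists by the volume form of $\mathrm{Fix}(g)$, and the parity is $\dim \mathrm{Fix}(g)$ \cite{pv}.

A monomial is $\Gamma$-invariant exactly when all its exponents agree mod $3$. It follows that in both cases, only $g = 1$ and $g \in \Gamma^\circ$ contribute, the latter with one dimension each. The invariant part of the Jacobian ring of $W_0$ is spanned by $1$ and $\kappa = u_1\cdots u_m$. In homology, the contribution of $g = 1$ is odd.

The product is computed in \cite{shklyarov}: for the potential $u^3$, the two twisted generators multiply to a nonzero multiple of $u$, and our case follows from the K\"unneth formula. The Riemann--Roch theorem and the residue functional $\mathit{tr}$ are in \cite{pv,murfet}.
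\end{proof}

\section{The main argument} \label{sec:main}

\subsection{Specialization}
We now state the two algebraic results on which the proof rests.

\begin{definition}
An object $E$ of $\scrD_b$ is {\em spherical} if $\Hom^*(E,E)$ is two-dimensional, with generators in degrees $0$ and $n$. An {\em orthogonal collection} is a tuple $(E_1,\dots,E_r)$ of spherical objects such that $\Hom^*(E_i,E_j) = 0$ for all $i \neq j$.
\end{definition}

\begin{theorem} \label{th:specialize}
If $\scrD_1$ contains an orthogonal collection of $r$ objects, then so does $\scrD_0$.
\end{theorem}

\begin{lemma} \label{th:lift}
Every spherical object of $\scrD_0$ is isomorphic to one obtained from $\scrD^{\gr}$ by reducing the grading.
\end{lemma}

The proofs are given in Section \ref{sec:chain}.

\subsection{A signature estimate}
The finer grading yields a pairing which detects odd-dimensional spheres.

\begin{proposition} \label{th:count}
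The size of any orthogonal collection in $\scrD_0$ satisfies \eqref{eq:bound}.
\end{proposition}

\begin{proof}
Use Lemma \ref{th:lift} to lift the objects to $E_1,\dots,E_r \in \scrD^{\gr}$. Their morphism spaces in $\scrD_0$ are the sums of $\Hom(E_i,E_j(\ell))$ over $\ell \in \bZ c + \bZ\beta$. These vanish for $i \neq j$. For $i = j$, they are spanned by the identity and its Serre dual, which has $\ell = \sigma = \beta + nc$.

Let $\chi$ be the Euler form on $K_0(\scrD^{\gr})$. Define operators $t_i[E] = -[E(\vartheta_i)]$, which satisfy $t_i^3 = 1$. The shift by $\beta$ acts as $\tau = t_1 \cdots t_m$. By what we have just said, $\chi(E_i,\tau^k E_j)$ equals $\delta_{ij}$, $-\delta_{ij}$, $0$ for $k = 0,1,2$. With $\zeta = e^{2\pi i/3}$, this gives
\begin{equation} \label{eq:orthonormal}
\frac{1}{1-\zeta} \sum_{k=0}^2 \zeta^k \chi(E_i,\tau^k E_j) = \delta_{ij}.
\end{equation}

Write $[E_i] = p_i(t)[A_0]$, where $p_i$ is a polynomial with integer coefficients. For exponents $a_k \in \{0,1,2\}$, the number $\chi(A_0, t^a A_0)$ is $(-1)^{a_1 + \cdots + a_m}$ if no $a_k$ equals $2$, and zero otherwise. By Fourier inversion,
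\[
\chi(pA_0,qA_0) = 3^{-m} \sum_z \overline{p(z)}\,q(z) \prod_{k=1}^m (1-\bar{z}_k).
\]
Here $z$ runs over $m$-tuples of cube roots of unity, and only $z \in \{\zeta,\bar\zeta\}^m$ contribute. The sum in \eqref{eq:orthonormal} picks out those $z$ with $z_1 \cdots z_m = \bar\zeta$. Equivalently, the number of entries equal to $\bar\zeta$ is $(m+1)/2 + 3s(z)$ for some integer $s(z)$. Since $1-\zeta = \sqrt{3}\,e^{-\pi i/6}$, such a $z$ satisfies
\[
\frac{1}{1-\zeta}\prod_{k=1}^m (1-\bar{z}_k) = 3^{(m-1)/2} (-1)^{s(z)}.
\]
Therefore, \eqref{eq:orthonormal} becomes
\[
3^{(1-m)/2} \sum_z (-1)^{s(z)}\, \overline{p_i(z)}\,p_j(z) = \delta_{ij}.
\]
So $r$ is at most the positive index of this Hermitian form. That index is the number of $z$ with $s(z)$ even, which is the right hand side of \eqref{eq:bound}.
\end{proof}

\subsection{Consequences}
We can now return to Lagrangian spheres.

\begin{proof}[Proof of Theorem \ref{th:main}]
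We claim that $\HF^*(L_i,L_i) \cong H^*(S^n;\bC)$. For $n \geq 5$, the minimal Maslov number $2n-2$ exceeds $n+1$, so Oh's spectral sequence \cite{oh} degenerates. For $n = 3$, the only alternative is $\HF^*(L_i,L_i) = 0$. That would imply $[L_i] = 0$ \cite{albers,biran-cornea}, contradicting Theorem \ref{th:essential}.

By assumption, $\HF^*(L_i,L_j) = 0$ for $i \neq j$. Corollary \ref{th:graded-hms} thus gives an orthogonal collection of $r$ objects in $\scrD_1$. Now apply Theorem \ref{th:specialize} and Proposition \ref{th:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:sharp}]
The upper bound is Theorem \ref{th:main}. It is attained by the vanishing cycles of Example \ref{th:segre}, which avoid a generic hyperplane. By Moser's theorem, the choice of smooth cubic and of smooth hyperplane section is irrelevant.
\end{proof}

\section{Chain level constructions} \label{sec:chain}

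\subsection{Removing constant terms}
We want the classes $\xi_g$ to act as derivations, and their constant terms are in the way. We deal with this by changing the generator of the category.

Let $f_1 = \theta_1\theta_2$ and $f_2 = \theta_3\theta_4$. Take $V = \Lambda[e_1,e_2]$ with $\deg e_i = c - \deg f_i$, and consider
\[
\delta = f_1 \otimes e_1 + f_2 \otimes e_2 \in (A \rtimes \Gamma) \otimes \mathit{End}(V).
\]
This solves the Maurer--Cartan equation, because $f_1$ and $f_2$ commute and any product of three $e_i$ vanishes. Let $\scrB$ be the endomorphism algebra of the resulting twisted complex. In other words, $\scrB$ is $(A \rtimes \Gamma) \otimes \mathit{End}(V)$, with the operations deformed by inserting $\delta$. Write $\mu$ for its $A_\infty$-structure, and $\scrB_0$, $\scrB_1$ for its specializations.

As a vector space, $\scrB$ has a basis of elements $b^k\theta_I g \otimes v$. Here $I \subset \{1,\dots,m\}$, and $v$ is an elementary matrix which changes the exponent of $e_i$ by $j_i \in \{-1,0,1\}$. The degree $\ell$ of such an element satisfies
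\begin{equation} \label{eq:basis}
|\ell| = \#I + j_1 + j_2 - k(2m-6) \leq m+2.
\end{equation}

Our twisted complex is obtained by taking the cone of $f_1$, and then that of $f_2$. Both endomorphisms are nilpotent, since they raise $|\cdot|$, which is bounded above. An object is split-generated by the cone of any nilpotent endomorphism. Hence $\scrB$ is Morita equivalent to $A \rtimes \Gamma$, and the same holds for the specializations.

\begin{lemma} \label{th:degrees}
(i) A basis element of degree $\sigma$ has $k = j_1 = j_2 = 0$ and $\#I = m$.

(ii) $\scrB$ vanishes in degree $-\beta$, and in the degrees $c - q\beta$ for all $q \geq 1$.
\end{lemma}

\begin{proof}
If $k \geq 1$, then $|\ell| \leq 8-m$, which is less than both $m$ and $2m-6$.

(i) It follows that $k = 0$. The conditions $w_1(\ell) = w_3(\ell) = 1$ exclude $j_1 = 1$ and $j_2 = 1$. Now use $|\ell| = m$ in \eqref{eq:basis}.

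(ii) The degrees $-\beta$ and $c-\beta$ have $w_m = 2$, which requires $k \geq 1$. But they also have $|\ell| \geq 2m-6$, a contradiction. For $q \geq 2$ we have $|c - q\beta| \geq 4m-9 > m+2$.
\end{proof}

Let $\Gamma' \subset \Gamma^\circ$ be the set of those $g$ with $g_1g_2 = 1$ or $g_3g_4 = 1$. It is closed under inversion. The map $g \mapsto (g_1g_2,g_3g_4,g_5,\dots,g_m)$ identifies its complement with the analogue of $\Gamma^\circ$ in $m-2$ variables. Hence
\begin{equation} \label{eq:more-than-half}
\#\Gamma' = 2^{m-2} > \tfrac{1}{2}\#\Gamma^\circ.
\end{equation}

\begin{lemma} \label{th:derivations}
For $g \in \Gamma'$, the class $\xi_g$ lifts to a $\bC[b]$-linear Hochschild cocycle on $\scrB$, of degree $\sigma$ and without constant term. If $\xi,\eta$ are linear combinations of these cocycles, then the Gerstenhaber bracket $[\xi,\eta]$ is the coboundary of a cochain $\rho$ of degree $-\beta$, again without constant term.
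\end{lemma}

\begin{proof}
First lift $\xi_g$ to $A \rtimes \Gamma$, order by order in $b$, staying in the sector $g$. The obstructions lie in $\HH^*(A_0 \rtimes \Gamma)$, in the degrees $\sigma + c - q\beta$ with $q \geq 1$. These have $|\cdot| \geq 3m-3 > 2m$, so the obstructions vanish by Proposition \ref{th:hh}. Here and below there is no convergence problem, since each multilinear component of a homogeneous cochain is polynomial in $b$.

Extend the cocycle to $\scrB$ by inserting $\delta$. By Lemma \ref{th:degrees}(i), the insertions do not contribute to the constant term. That term is therefore a multiple of $\theta_1\cdots\theta_m g \otimes \mathit{id}_V$.

Suppose that $g_1g_2 = 1$, the other case being symmetric. Let $\iota = \partial/\partial e_1 \in \mathit{End}(V)$, and consider $a = \theta_3\cdots\theta_m g \otimes \iota$, which has degree $\sigma - c$. By Lemma \ref{th:degrees}(i) again, the only surviving part of $\mu^1(a)$ is the commutator with $f_1 \otimes e_1$. Since $f_1$ commutes with $g$ and with the $\theta_i$,
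\[
\mu^1(a) = \pm\theta_1\cdots\theta_m g \otimes (e_1\iota + \iota e_1) = \pm\theta_1\cdots\theta_m g \otimes \mathit{id}_V.
\]
Subtracting a multiple of the Hochschild coboundary of $a$ removes the constant term.

The bracket $[\xi,\eta]$ is a cocycle of degree $2\sigma - c$. The obstructions to its exactness lie in the degrees $2\sigma - c - q\beta$ with $q \geq 0$. For $q = 0$ we have $|\cdot| = 2m-3 \notin \{0,m,2m\}$, and for $q \geq 1$ we have $|\cdot| \geq 4m-9 > 2m$. So a primitive $\rho$ exists. It has degree $2\sigma - 2c = -\beta$, hence no constant term by Lemma \ref{th:degrees}(ii).
\end{proof}

Let $P$ be the span of the cocycles $\xi_g$, $g \in \Gamma'$.

\subsection{Equivariant modules}
Consider a finite-dimensional $A_\infty$-algebra with bar coalgebra $T$, and a finite-dimensional module $M$. The module structure is a differential $Q$ on the comodule $T \otimes M$. Let $\xi$ be an even coderivation of $T$ without constant term.

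By a {\em $\xi$-operator} we mean an even endomorphism $\nabla$ of $T \otimes M$ such that the coaction intertwines $\nabla$ with $\xi \otimes 1 + 1 \otimes \nabla$. Equivalently, $\nabla$ is the sum of $\xi \otimes 1$ and the comodule map associated to some $\nu: T \otimes M \rightarrow M$.

Both $\xi$ and $\nabla$ preserve the filtration by tensor length, whose steps are finite-dimensional. They therefore decompose into semisimple and locally nilpotent parts. Jordan decomposition is compatible with tensor products and with intertwining maps. This gives:

\begin{lemma} \label{th:jordan}
The semisimple part $\nabla_s$ is a $\xi_s$-operator, and the locally nilpotent part $\nabla_n$ is a $\xi_n$-operator. If $[\nabla,Q] = aQ$ for some $a \in \bC$, then $[\nabla_s,Q] = aQ$ and $[\nabla_n,Q] = 0$. If $\nabla$ is $\bar\bL$-homogeneous, both parts are homogeneous of the same degree. \qed
\end{lemma}

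\begin{proof}[Proof of Lemma \ref{th:lift}]
Represent the object by a minimal $A_0$-module $M$. Let $\xi$ be the coderivation which multiplies each homogeneous element of $T$ by the value of $|\cdot|$ on its degree. Then $[\xi \otimes 1,Q] - 3Q$ is a closed comodule map of degree $c$. It is exact, because $\Hom(M,M[1]) = 0$. So there is a $\xi$-operator $\nabla$ of degree $0$ with $[\nabla,Q] = 3Q$. By Lemma \ref{th:jordan}, we may assume that it is semisimple.

Choose a degree-preserving projection of $T \otimes M$ onto its length zero part $M$, which commutes with $\nabla$. The induced comodule automorphism conjugates $\nabla$ to $\xi \otimes 1 + 1 \otimes (\nabla|M)$. After applying that automorphism, the eigenspaces of $\nabla|M$ refine the grading of the module to one by $\bar\bL \times \bC$.

The algebra is graded by the subgroup $\bL \subset \bar\bL \times \bC$, embedded using $|\cdot|$. Since $M$ is indecomposable, it lives in a single coset. Adding a constant to $\nabla$ moves that coset to $\bL$ itself.
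\end{proof}

For the rest of this section, fix an orthogonal collection in $\scrD_1$. Represent it by finite-dimensional $\bar\bL$-graded $\scrB_1$-modules $M_1,\dots,M_r$. Since $\sigma - c$ is even, elements of $P$ give even coderivations of the bar coalgebra.

\begin{lemma} \label{th:equivariant}
There is a nonzero $\xi \in P$ such that each $M_i$ carries a locally nilpotent $\xi$-operator of degree $\sigma - c$ which commutes with $Q$.
\end{lemma}

\begin{proof}
The obstruction to finding a $\xi$-operator which commutes with $Q$ is the image of $[\xi]$ in $\Hom(M_i,M_i[n]) \cong \bC$. By Serre duality, it vanishes if and only if
\begin{equation} \label{eq:linear}
\mathit{tr}([\xi] \cap \mathit{ch}(M_i)) = 0.
\end{equation}
All the spaces $\Hom^*(M_i,M_j)$ have Euler characteristic zero, including those with $i = j$. By Proposition \ref{th:hh}(ii), the classes $\mathit{ch}(M_i)$ span an isotropic subspace, whose dimension is at most $\frac12\#\Gamma^\circ$. In view of \eqref{eq:more-than-half}, the equations \eqref{eq:linear} have a common nonzero solution.

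Over $\bC[b]$, the coderivation $\xi$ raises $|\cdot|$ by $m-3 > 0$ and does not increase tensor length. By \eqref{eq:basis} it is locally nilpotent, and it remains so at $b = 1$. Lemma \ref{th:jordan} now allows us to replace each $\xi$-operator by its locally nilpotent part.
\end{proof}

Fix this $\xi$, and let $\nu_i$ be the map which describes the $\xi$-operator on $M_i$. Its component $\nu_i^0: M_i \rightarrow M_i$ is a nilpotent chain map.

\subsection{The twisted algebra}
Take some $\eta \in P$, to be specified shortly, and $\rho$ as in Lemma \ref{th:derivations}. Introduce odd variables $\epsilon_1,\epsilon_2$ of degree $2c - \sigma$. With the appropriate sign for $\rho$,
\[
\mu_\epsilon = \mu + \epsilon_1\xi + \epsilon_2\eta + \epsilon_1\epsilon_2\rho
\]
is a $\Lambda[\epsilon_1,\epsilon_2]$-linear $A_\infty$-structure without curvature.

Let $x,y$ be even variables of degree $c - \sigma$. Consider the de Rham complex
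\[
\Omega = \Lambda[\epsilon_1,\epsilon_2] \otimes \bC[x,y], \qquad d = \epsilon_1\partial_x + \epsilon_2\partial_y.
\]
Given a parameter $t$ of degree $2c - 2\sigma = \beta$, we equip it with the product
\begin{equation} \label{eq:moyal}
\alpha \ast \alpha' = \sum_{k \geq 0} \frac{t^k}{k!}\, (\partial_y^k\alpha)(\partial_x^k\alpha').
\end{equation}
This makes $\Omega$ a dg algebra, in which the $\epsilon_i$ are closed and graded central.

Let $\scrC_{b,t}$ be the tensor product, over $\Lambda[\epsilon_1,\epsilon_2]$, of the $A_\infty$-structure $\mu_\epsilon$ with this dg algebra. Its underlying space is $\scrB \otimes \Omega$, and its operations are
\[
(a_1\alpha_1,\dots,a_k\alpha_k) \longmapsto \pm\mu_\epsilon^k(a_1,\dots,a_k)\, \alpha_1 \ast \cdots \ast \alpha_k,
\]
with $d$ added for $k = 1$. The operators $\partial_x$ and $\partial_y$ are commuting, locally nilpotent, strict derivations of $\scrC_{b,t}$.

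Let $\ev: \scrB \otimes \Omega \rightarrow \scrB$ be the map which sets $x,y,\epsilon_1,\epsilon_2$ to zero. The differential $d + \mu_\epsilon^1$ does not involve $t$. Its four terms $\mu^1,\xi^1,\eta^1,\rho^1$ raise $|\cdot|$ on the factor $\scrB$ by $3$, $m-3$, $m-3$ and $2m-9$, respectively, and all these numbers are positive. By \eqref{eq:basis}, the homological perturbation lemma applies to the standard contraction of $(\Omega,d)$. It shows that $\ev$ is a $\bC[b]$-linear homotopy equivalence onto $(\scrB,\mu^1)$.

For $t = 0$, the map $\ev$ also respects all higher operations. In particular, $\scrC_{1,0}$ is quasi-isomorphic to $\scrB_1$. The next statement says that turning on $t$ cancels $b$.

\begin{proposition} \label{th:untwist}
For a suitable $\eta \in P$, the $\bar\bL$-graded $A_\infty$-algebra $\scrC_{1,1}$ is quasi-isomorphic to $\scrB_0$.
\end{proposition}

\begin{proof}
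Set $t = b$, which is compatible with the $\bL$-grading. Then $\scrC_{b,b}$ is a graded deformation of $\scrC_{0,0} \simeq \scrB_0$ over $\bC[b]$. Its first order class is a sum of two terms.

The first term is the class of the deformation $\scrB$ itself. It has degree $2c - \beta = 2\sigma$, so it is a multiple of $\kappa$. The second term comes from \eqref{eq:moyal}, and is the cup product of the Hochschild cocycles $\partial_y$ and $\partial_x$.

To identify these cocycles, consider $\partial/\partial\epsilon_1$ as a Hochschild cochain on $\scrC_{0,0}$. Up to signs, its coboundary is $\partial_x + \xi + \epsilon_2\rho$. Hence $\ev$ identifies $[\partial_x]$ with $\pm[\xi]$, and similarly $[\partial_y]$ with $\pm[\eta]$. The second term is therefore $\pm[\xi][\eta]$. Since $\xi \neq 0$ and $\Gamma'$ is closed under inversion, Proposition \ref{th:hh}(i) allows us to choose $\eta \in P$ so that the two terms cancel.

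Use the homotopy equivalence above to transfer the $A_\infty$-structure of $\scrC_{b,b}$ to the graded $\bC[b]$-module $\scrB$. Suppose that the result is constant modulo $b^q$. Its term of order $q$ is then a Hochschild cocycle of degree $2c - q\beta$. This is exact: for $q = 1$ by the choice of $\eta$, and for $q \geq 2$ because $|2c - q\beta| \geq 4m-6 > 2m$.

A primitive $h$ has degree $c - q\beta$, hence no constant term by Lemma \ref{th:degrees}(ii). So $\exp(\pm b^q h)$ is an $A_\infty$-isomorphism, and it makes the structure constant modulo $b^{q+1}$. The infinite composition of these isomorphisms trivializes the deformation. By homogeneity, each component of that composition and of its inverse is polynomial in $b$. We may therefore set $b = 1$.
\end{proof}

\subsection{Twisted modules}
From now on, $b = 1$ and $t \in \{0,1\}$. Adding $\epsilon_1\nu_i$ to the structure maps of $M_i$ makes $M_i \otimes \Lambda[\epsilon_1]$ into a module over $\mu_\epsilon$, on which $\epsilon_2$ acts trivially. On the other hand, the de Rham complex $\Lambda[\epsilon_1] \otimes \bC[x]$ is a dg module over $(\Omega,\ast)$, where $y$ acts as $t\partial_x$ and $\epsilon_2$ as zero. Their tensor product over $\Lambda[\epsilon_1]$ is an $\bar\bL$-graded $\scrC_{1,t}$-module
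\[
N_{i,t} = M_i \otimes \Lambda[\epsilon_1] \otimes \bC[x].
\]

As a complex, $N_{i,t}$ is independent of $t$. Up to a shift, it is the cone of $\partial_x + \nu_i^0$ acting on $M_i[x]$. Because $\nu_i^0$ is nilpotent, that map is onto, with kernel $\exp(-x\nu_i^0)M_i$. Hence, setting $x = \epsilon_1 = 0$ gives a quasi-isomorphism of complexes $N_{i,t} \rightarrow M_i$. This has two consequences.

\begin{itemize}
\item For $t = 0$, the map is a strict module homomorphism over $\ev$. So the $N_{i,0}$ have the same morphism spaces as the $M_i$.
\item For $t = 1$, Proposition \ref{th:untwist} turns the $N_{i,1}$ into nonzero $\scrB_0$-modules with finite-dimensional cohomology. These are perfect, so their morphism spaces are finite-dimensional and satisfy Serre duality.
\end{itemize}

It remains to compare the two. Fix $i,j$, and let $T$ now be the bar coalgebra of $\scrC_{1,t}$. The total $\bZ/2$-graded morphism complex is
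\[
\scrH_t = \Hom_{\bC}(T \otimes N_{i,t}, N_{j,t}).
\]
The operator $\partial_x$ acts locally nilpotently on the source and target, and commutes with all structure maps. Hence $D = [\partial_x,\cdot]$ is an even chain map $\scrH_t \rightarrow \scrH_t$.

\begin{lemma} \label{th:compare}
(i) $D$ is onto, and $D - \lambda$ is bijective for every $\lambda \in \bC^*$.

(ii) Up to isomorphism, the complex $\ker(D)$ is independent of $t$.
\end{lemma}

\begin{proof}
(i) Let $J$ be integration from $0$ to $x$ on the target. For any $\phi$, the map $\psi = \sum_k J^{k+1}\phi\,\partial_x^k$ satisfies $D\psi = \phi$. The inverse of $D - \lambda$ is $-\sum_k \lambda^{-k-1}D^k$. By local nilpotence, both sums are finite on each input.

(ii) On a tensor product of copies of the algebra followed by the module, define an invertible operator
\[
\Theta = \exp\Big(t \sum_{p<q} \partial_y^{(p)}\partial_x^{(q)}\Big),
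\]
where the superscripts indicate the factors acted on. By \eqref{eq:moyal}, each structure map of the algebra or the modules is its counterpart for $t = 0$, precomposed with $\Theta$. We claim that $\phi \mapsto \phi\,\Theta$ is the required isomorphism. It preserves $\ker(D)$, because $\Theta$ commutes with $\partial_x$.

The differential on $\scrH_t$ has two kinds of terms. In the first kind, a structure map is applied to a block of inputs before $\phi$. The pairs $p<q$ inside the block account for the $t$-dependence of that map. The other pairs can be moved through it, because $\partial_x$ and $\partial_y$ are derivations. If the block contains the module, only $\partial_x$ needs to be moved, since the module comes last. So these terms match.

In the second kind, a structure map of $N_{j,t}$ is applied to some inputs and to the output of $\phi$. The comparison is the same, except that one has to move $\partial_x$ through $\phi$. That is possible when $D\phi = 0$.
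\end{proof}

\begin{proof}[Proof of Theorem \ref{th:specialize}]
By Lemma \ref{th:compare}(i), the map induced by $D$ on the finite-dimensional space $H^*(\scrH_t)$ is nilpotent. The short exact sequence
\[
0 \rightarrow \ker(D) \longrightarrow \scrH_t \stackrel{D}{\longrightarrow} \scrH_t \rightarrow 0
\]
shows that its number of Jordan blocks is $\frac12\dim H^*(\ker(D))$. By Lemma \ref{th:compare}(ii), that number is the same for $t = 0$ and $t = 1$.

If $i \neq j$, there are no blocks for $t = 0$. Hence $H^*(\scrH_1) = 0$.

If $i = j$, there are at most two blocks. The algebra $R = H^*(\scrH_1)$ is nonzero, and its even and odd parts have the same dimension by Serre duality. So each part consists of exactly one block. Now $D$ is a derivation of $R$, and therefore $D1 = 0$. Moreover, $1$ is not in the image of $D$. Indeed, if $Da = 1$, the commutator of $D$ with multiplication by $a$ would be the identity, which is impossible by taking traces. So the even block has size one, and $\dim R = 2$.

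In particular, each $N_{i,1}$ is indecomposable. After a shift, it lies in the block $\scrD_0$. By Serre duality, its odd endomorphism has degree $\sigma$, which equals $nc$ in $\bar\bL$. These objects form an orthogonal collection.
\end{proof}

\section{The three-dimensional case} \label{sec:three}

This section proves Theorem \ref{th:essential}. Its notation is independent of the preceding ones. Suppose, for a contradiction, that a cubic threefold $X$ contains a Lagrangian sphere $L$ which is rationally nullhomologous. Since $H_3(X;\bZ)$ is torsion-free, $L$ is also integrally nullhomologous.

\subsection{The conifold transition}
By \cite[Theorem 2.9]{sty}, one can replace $L$ by a symplectic two-sphere $C$ with normal bundle $\EuScript O(-1)^{\oplus 2}$. The outcome is a closed symplectic manifold $Y$. The area of $C$ can be taken arbitrarily small, and in that limit the symplectic form converges to the original one away from $C$.

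We have $b_1(Y) = 0$, $b_2(Y) = 2$ and $b_3(Y) = 10$. The hyperplane class gives $H \in H^2(Y;\bZ)$ with
\[
H^3 = 3, \qquad H \cdot C = 0, \qquad c_1(Y) = 2H.
\]
A chain bounding $L$ gives $D_1 \in H^2(Y;\bZ)$ with $D_1 \cdot C = 1$. Set
\[
e = D_1H^2, \qquad D = D_1 - \tfrac{e}{3}H, \qquad \gamma = D^2H = D_1^2H - \tfrac{e^2}{3}.
\]
Since $Y$ is {\em Spin}, $\mathit{Sq}^2(D_1H) = D_1^2H + e$ vanishes mod $2$. Hence $3\gamma$ is an even integer. It is also congruent to $-e^2$ mod $3$. In particular,
\begin{equation} \label{eq:excluded}
3\gamma \neq -1,-2.
\end{equation}

\subsection{Gromov--Witten invariants}
Let $l = H^2/3$. The bases $(1,H,D)$ and $(\pt,l,C)$ are Poincar\'e dual. Using genus zero invariants, write
\[
\langle \cdots \rangle_d = \sum_{H \cdot B = d} \mathit{GW}^Y_B(\cdots)\, e^{z D \cdot B},
\]
which is a formal Laurent series in $e^{z/3}$. Set
\[
f = \langle \pt \rangle_1, \quad a = \langle l,l \rangle_1, \quad p = \langle l,C \rangle_1, \quad s = \langle C,C \rangle_1, \quad k = \langle \pt,\pt \rangle_2.
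\]

\begin{lemma} \label{th:gw}
(i) $f,a,k$ are finite sums, with $f(0) = 6$, $a(0) = 5$, $k(0) = 6$.

(ii) The classes $B \neq 0$ with $H \cdot B = 0$ and nonzero invariant are the $B = jC$ with $j \geq 1$. Their invariants are $j^{-3}$.
\end{lemma}

\begin{proof}
(i) This is the comparison theorem of Li and Ruan \cite[Theorem B]{li-ruan}: an invariant of $X$ in a nonzero class is the sum of the corresponding invariants of $Y$, over all lifts of that class. Since our $Y$ need not be projective, we recall why it follows from their symplectic degeneration formula.

Symplectic cutting decomposes $X$ and $Y$ into a common piece $\tilde{Y}$ (up to deformation) and a local piece. The pieces are joined along $E = \bC P^1 \times \bC P^1$. The local piece is a quadric threefold for $X$, and $\mathbb P(\EuScript O(-1)^{\oplus 2} \oplus \EuScript O)$ for $Y$. In both cases its first Chern class is $3E$.

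Put the insertions $\pt$ and $l$ on $\tilde{Y}$. A component in the local piece, with $q \geq 1$ contact points of total multiplicity $v \geq q$, moves in complex virtual dimension $2v+q$. This exceeds $\dim E^q = 2q$, so its contribution vanishes. Both sides therefore equal the same sum of relative invariants of $(\tilde{Y},E)$, with no contact points. That sum is finite by Gromov compactness, applied to the degeneration of $X$.

The values $6,5,6$ are the invariants of the cubic threefold \cite{beauville}. They count lines through a point, lines meeting two lines, and conics through two points.

(ii) Fix $j$, and use an almost complex structure which is standard near $C$. If the area of $C$ is small enough, monotonicity confines all curves of class $jC$ to a small neighbourhood of $C$. They are then covers of $C$, and the Aspinwall--Morrison formula \cite{voisin} applies.
\end{proof}

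Write $\psi = D^3 + e^z/(1-e^z)$. This has a simple pole at $z = 0$, with residue $-1$. Let primes denote derivatives in $z$. By Lemma \ref{th:gw}(ii) and the divisor axiom, the small quantum product of $Y$ satisfies
\begin{equation} \label{eq:products}
\begin{aligned}
H \star H &= 3l + f, & H \star D &= \gamma C + f', \\
H \star l &= \pt + aH + pD, & D \star l &= a'H + p'D, \\
H \star C &= pH + sD, & D \star C &= \pt + p'H + s'D, \\
H \star \pt &= fl + f'C + 2k, \qquad & D \star \pt &= f'l + f''C + k', \\
D \star D &= \gamma l + \psi C + f''.
\end{aligned}
\end{equation}

\subsection{Associativity}
The operators $H\star$ and $D\star$ commute. Apply this to $H$, to $D$, and to $l$, in the last case keeping only the coefficient of $1$. The outcome is
\begin{gather}
3a' = \gamma p + f', \qquad 3p' + f = \gamma s, \label{eq:a1} \\
\gamma p' = \gamma a + \psi p + f'', \qquad \gamma s' + f' = \gamma p + \psi s, \label{eq:a2} \\
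k' + af' + pf'' = a'f + p'f'. \label{eq:a3}
\end{gather}

Next, take $\alpha_1,\alpha_2 \in H^3(Y;\bQ)$ with intersection number one. Then $\alpha_1 \star \alpha_2 = \pt + \lambda_1 H + \lambda_2 D$ for some series $\lambda_1,\lambda_2$. The product $H \star \alpha_1$ lies in $H^1 \oplus H^5 = 0$, so $H \star (\alpha_1 \star \alpha_2) = 0$. By \eqref{eq:products}, this says that
\begin{equation} \label{eq:a4}
f + 3\lambda_1 = 0, \qquad f' + \gamma\lambda_2 = 0, \qquad 2k + \lambda_1 f + \lambda_2 f' = 0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:essential}]
If $\gamma = 0$, then \eqref{eq:a4} shows that $f$ is the constant $6$. Then \eqref{eq:a1} gives $p' = -2$, which is impossible for a Laurent series in $e^{z/3}$. So $\gamma \neq 0$.

It follows from \eqref{eq:a1} that $p$ and $s$ are finite sums as well. All our equations are therefore identities between meromorphic functions of $z$. From \eqref{eq:a4} we get
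\begin{equation} \label{eq:a5}
2k = \frac{f^2}{3} + \frac{(f')^2}{\gamma}.
\end{equation}
Inserting the values from Lemma \ref{th:gw} gives $f'(0) = 0$. Write $F = f''(0)$.

Since $\psi$ has a pole, \eqref{eq:a2} forces $p(0) = s(0) = 0$. Then \eqref{eq:a1} yields $p'(0) = -2$ and $3a''(0) = F - 2\gamma$. At $z = 0$, the first equation in \eqref{eq:a2} reads $-2\gamma = 5\gamma + 2 + F$, so
\begin{equation} \label{eq:linear-f}
F = -7\gamma - 2.
\end{equation}

Differentiating \eqref{eq:a3} once gives $k''(0) = 6a''(0) - 5F = -3F - 4\gamma$. Differentiating \eqref{eq:a5} twice gives $k''(0) = 2F + F^2/\gamma$. Equating these, we find
\[
(F + \gamma)(F + 4\gamma) = 0.
\]
Together with \eqref{eq:linear-f}, this implies $3\gamma = -1$ or $3\gamma = -2$, contradicting \eqref{eq:excluded}.
\end{proof}

\section{An analogy} \label{sec:analogy}

This section is only meant as motivation. The ring in Proposition \ref{th:hh}(i) looks like the cohomology of a closed surface, with $\kappa$ as the area class. Given disjoint curves on a surface, one can change the total area without disturbing them, by inserting a cylinder along a further curve which avoids them all. The class $\xi$ from Lemma \ref{th:equivariant} corresponds to that further curve, and the twist \eqref{eq:moyal} corresponds to the insertion.

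The same picture indicates why our method is limited to degree three. For a Fano hypersurface of degree $d$, the even part of the corresponding ring is $\bC[\kappa]/\kappa^{d-1}$. Products of odd classes give multiples of $\kappa^{d-2}$, whereas the deformation that has to be undone is $\kappa$ itself.

\begin{thebibliography}{99}

\bibitem{albers} P.~Albers, On the extrinsic topology of Lagrangian submanifolds, {\em Int. Math. Res. Not.} (2005), 2341--2371; erratum, ibid. (2010).

\bibitem{beauville} A.~Beauville, Quantum cohomology of complete intersections, {\em Mat. Fiz. Anal. Geom.} 2 (1995), 384--398.

\bibitem{biran-cornea} P.~Biran and O.~Cornea, Rigidity and uniruling for Lagrangian submanifolds, {\em Geom. Topol.} 13 (2009), 2881--2989.

\bibitem{bnr} M.~Borodzik, A.~N\'emethi and A.~Ranicki, On the semicontinuity of the mod $2$ spectrum of hypersurface singularities, {\em J. Algebraic Geom.} 24 (2015), 379--398.

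\bibitem{dyckerhoff} T.~Dyckerhoff, Compact generators in categories of matrix factorizations, {\em Duke Math. J.} 159 (2011), 223--274.

\bibitem{entov-polterovich} M.~Entov and L.~Polterovich, Rigid subsets of symplectic manifolds, {\em Compos. Math.} 145 (2009), 773--826.

\bibitem{futaki-ueda} M.~Futaki and K.~Ueda, Homological mirror symmetry for Brieskorn--Pham singularities, {\em Selecta Math.} 17 (2011), 435--452.

\bibitem{gerstenhaber} M.~Gerstenhaber, On the deformation of rings and algebras III, {\em Ann. of Math.} 88 (1968), 1--34.

\bibitem{ksw} A.~Keating, I.~Smith and M.~Wemyss, Splitting symplectic monodromy, arXiv:2601.20438.

\bibitem{kmv} B.~Keller, D.~Murfet and M.~Van den Bergh, On two examples by Iyama and Yoshino, {\em Compos. Math.} 147 (2011), 591--612.

\bibitem{li-ruan} A.-M.~Li and Y.~Ruan, Symplectic surgery and Gromov--Witten invariants of Calabi--Yau $3$-folds, {\em Invent. Math.} 145 (2001), 151--218.

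\bibitem{li} Y.~Li, Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres, arXiv:1907.09257.

\bibitem{murfet} D.~Murfet, Residues and duality for singularity categories of isolated Gorenstein singularities, {\em Compos. Math.} 149 (2013), 2071--2100.

\bibitem{oh} Y.-G.~Oh, Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings, {\em Int. Math. Res. Not.} (1996), 305--346.

\bibitem{pv} A.~Polishchuk and A.~Vaintrob, Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations, {\em Duke Math. J.} 161 (2012), 1863--1926.

\bibitem{seidel-am} P.~Seidel, Lagrangian homology spheres in $(A_m)$ Milnor fibres via $\bC^*$-equivariant $A_\infty$-modules, {\em Geom. Topol.} 16 (2012), 2343--2389.

\bibitem{seidel} P.~Seidel, Disjoinable Lagrangian spheres and dilations, {\em Invent. Math.} 197 (2014), 299--359; arXiv:1307.4819.

\bibitem{seidel-solomon} P.~Seidel and J.~Solomon, Symplectic cohomology and $q$-intersection numbers, {\em Geom. Funct. Anal.} 22 (2012), 443--477.

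\bibitem{sheridan} N.~Sheridan, On the Fukaya category of a Fano hypersurface in projective space, {\em Publ. Math. IH\'ES} 124 (2016), 165--317; arXiv:1306.4143.

\bibitem{shklyarov} D.~Shklyarov, On Hochschild invariants of Landau--Ginzburg orbifolds, {\em Adv. Theor. Math. Phys.} 24 (2020), 189--258; arXiv:1708.06030.

\bibitem{sty} I.~Smith, R.~Thomas and S.-T.~Yau, Symplectic conifold transitions, {\em J. Differential Geom.} 62 (2002), 209--242.

\bibitem{varchenko} A.~Varchenko, Semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface, {\em Dokl. Akad. Nauk SSSR} 270 (1983), 1294--1297.

\bibitem{voisin} C.~Voisin, A mathematical proof of a formula of Aspinwall and Morrison, {\em Compositio Math.} 104 (1996), 135--151.

\end{thebibliography}

\end{document}
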